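\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\def\ve{\varepsilon}
\def\E{\mathbb E}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{Eigenvalue distribution in nonlocal spectral problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the limit distribution of the complex eigenvalues of convolution type operators with locally periodic coefficients, after a polynomially small random perturbation of short range. Its logarithmic potential is the infimum of a convex integral functional built from the cell problem. For multidimensional Toeplitz matrices we prove the conjectured amoeba formula, with a random potential confined to a thin boundary layer.
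\end{abstract}

\section{Introduction}

The subject of this paper is the complex spectrum of non-selfadjoint convolution type operators
\begin{equation}\label{op}
\mathcal L_\ve\rho(x)=-\frac1{\ve^d}\int_\Omega J\Bigl(\frac{x-y}\ve\Bigr)\kappa\Bigl(x,y,\frac x\ve,\frac y\ve\Bigr)\rho(y)\,dy+a\Bigl(x,\frac x\ve\Bigr)\rho(x)
\end{equation}
in a bounded domain $\Omega\subset\R^d$, where $\kappa$ and $a$ are periodic in the fast variables. Away from the range of $a$ the spectrum is discrete, and a fixed region of the plane may contain of order $\ve^{-d}$ eigenvalues. We ask how they are distributed as $\ve\to0$.

Operators \eqref{op} describe nonlocal dispersal, and an asymmetric kernel can produce a large effective drift \cite{PZ}. For positive kernels, Piatnitski and Rybalko \cite{PR} proved that the bottom point of the spectrum tends to
\begin{equation}\label{bottom}
-\Lambda=\sup_W\min_{x\in\overline\Omega}H(\nabla W(x),x),
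\end{equation}
where $H$ is the bottom of the spectrum of a cell problem. For periodic media they also found the eigenvalues at distance $O(\ve^2)$ from the bottom. Expansions for symmetric kernels without microstructure are given in \cite{RR}. These results concern finitely many eigenvalues. They rest on positivity or symmetry, which say little about the rest of a non-real spectrum.

The first guess for the remaining eigenvalues is Weyl's law, which counts them by the phase space volume on which the symbol takes given values. This guess is wrong. Conjugation by $e^{W(x)/\ve}$ changes the symbol and leaves the spectrum as it is. For banded Toeplitz matrices in dimension one the correct law was found by Schmidt and Spitzer \cite{SS} and Hirschman \cite{Hi}. In higher dimensions the limit can depend on the shape of the domain; see \cite{ZYF} and Remark \ref{square}. Wang, Song and Wang \cite{WSW} proposed, on heuristic and numerical grounds, that for a generic or disordered boundary there is a universal limit, whose potential is the minimum of the Ronkin function of the symbol. This is known as the amoeba formula. We know of no earlier proof of it for $d\ge2$.

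Non-selfadjoint spectra are unstable, so it is customary to study them after a small random perturbation. Perturbations of long range destroy the invariance under conjugation and restore Weyl's law \cite{HS,BPZ,SV}. Sj\"ostrand \cite{Sj} obtained Weyl's law for random potentials, assuming that the symbol is even in the momentum. An asymmetric operator with a perturbation of short range is covered by neither theory.

We treat this case. Theorem \ref{main} shows that, after a random perturbation of size $\ve^N$ and range $O(\ve)$, the eigenvalues of \eqref{op} are distributed according to
\[
\frac1{2\pi}\Delta_\lambda\ \inf_W\int_\Omega R(\lambda,x,\nabla W(x))\,dx ,
\]
where $R$ is the mean logarithm of the determinant of the cell problem. This is the counterpart of \eqref{bottom} for the whole discrete spectrum. Theorem \ref{amoeba} proves the amoeba formula for Toeplitz matrices whose only randomness is a potential near the boundary. Without a perturbation we obtain only an upper bound for the potential, and the example in Remark \ref{square} shows that this bound can be strict.

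Every $W$ gives an upper bound for the determinant. The difficulty is to exclude any further cancellation. We show that, for an arbitrary matrix, a random perturbation of prescribed entries raises the determinant to the bound given by the best diagonal conjugation (Lemma \ref{gauge}). This is an approximate form of Murota's duality for valuated matroid intersection \cite{Mu}. The shortest cycle argument in its proof follows an idea of Brown, Laddha, Pittu, Singh and Tetali \cite{BLPST}. What remains is the homogenization of a convex functional of the conjugating weight. The resulting variational problem is analogous to that for dimer models \cite{CKP,KOS}, where the determinant has no cancellations.

Section \ref{setup} contains the assumptions and the statement of Theorem \ref{main}. In Section \ref{periodic} we develop the tools and prove the amoeba formula. Theorem \ref{main} is proved in Section \ref{locper}.

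\section{Problem setup. Convergence result for the eigenvalue distribution}\label{setup}

Let $\Omega$ be a bounded Lipschitz domain, let $\mathbb T^d=\R^d/\Z^d$, and assume that
\begin{equation}\label{ass}
J\in C_0^\infty(\R^d),\qquad \kappa\in C^\infty(\R^d\times\R^d\times\mathbb T^d\times\mathbb T^d),\qquad a\in C^\infty(\R^d\times\mathbb T^d;\R).
\end{equation}
This is more regularity than in \cite{PR}, but $J$ and $\kappa$ may be complex valued. Let $[a_-,a_+]$ be the range of $a$ on $\overline\Omega\times\mathbb T^d$, and put $\mathcal O=\mathbb C\setminus[a_-,a_+]$. Fix an integer $r\ge1$ with $\operatorname{supp}J\subset[-r,r]^d$.

We now describe the perturbation. Let $\chi_1,\chi_2,\dots$ be the orthonormal tensor Legendre polynomials on $Y=[0,1)^d$, ordered by degree. Put $\chi_{zj}(x)=\ve^{-d/2}\chi_j(x/\ve-z)$ on the cell $\ve(z+Y)$, $z\in\Z^d$, and $\chi_{zj}=0$ elsewhere. Fix $s>1$ and $N>0$, and set
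\begin{equation}\label{noise}
G=\sum_{|z-z'|_\infty\le r}\ \sum_{j,l\ge1}(jl)^{-s}g_{zj,z'l}\,\chi_{zj}\otimes\chi_{z'l},\qquad
\mathcal L_\ve^\omega=\mathcal L_\ve-\ve^N1_\Omega G1_\Omega .
\end{equation}
Here $z,z'$ run over the cells that meet $\Omega$, and the $g_{zj,z'l}$ are independent standard complex Gaussian variables. The perturbation has range $O(\ve)$. With probability tending to one its norm in $L^2(\Omega)$ is $O(\ve^N|\log\ve|^{1/2})$.

For $\zeta\in\mathbb C^d$ consider the trace class operator
\[
\mathcal K(x,\zeta)\varphi(\xi)=\int_{\R^d}J(\xi-\eta)e^{\zeta\cdot(\xi-\eta)}\kappa(x,x,\xi,\eta)\varphi(\eta)\,d\eta
\]
in $L^2(\mathbb T^d)$. For $\lambda\in\mathcal O$ define
\begin{align}
D(\lambda,x,\zeta)&=\det\bigl(I-\mathcal K(x,\zeta)(a(x,\cdot)-\lambda)^{-1}\bigr),\notag\\
R(\lambda,x,p)&=\frac1{(2\pi)^d}\int_{[0,2\pi]^d}\log|D(\lambda,x,p+i\theta)|\,d\theta,\qquad p\in\R^d,\notag\\
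\Psi(\lambda)&=\inf_{W\in C_0^\infty(\R^d)}\int_\Omega R(\lambda,x,\nabla W(x))\,dx.\label{Psi}
\end{align}
The value $-\infty$ is allowed. Since $\log|D|$ is plurisubharmonic in $\zeta$ and periodic in $\theta$, the function $R$ is convex in $p$.

\begin{thm}\label{main}
Let \eqref{ass} hold, and let $d\ge1$, $s>1$, $N>0$. Then $\Psi\in L^1_{\rm loc}(\mathcal O)$, and $\mu=\frac1{2\pi}\Delta\Psi$ is a nonnegative measure on $\mathcal O$. The eigenvalues $\lambda_\ve^{(j)}\in\mathcal O$ of $\mathcal L_\ve^\omega$, counted with algebraic multiplicity, satisfy
\[
\ve^d\sum_jf(\lambda_\ve^{(j)})\longrightarrow\int f\,d\mu\qquad\text{in probability as }\ve\to0,
\]
for every continuous $f$ with compact support in $\mathcal O$.
\end{thm}

\begin{rem}
Weyl's law corresponds to $W=0$ in \eqref{Psi}. If $J$ is even and $\kappa(x,x,\xi,\eta)$ is symmetric in $\xi,\eta$, then $R$ is even in $p$, so $W=0$ is optimal and Weyl's law holds. If the coefficients do not depend on the slow variables, then $\Psi(\lambda)=|\Omega|\inf_pR(\lambda,p)$, and the shape of $\Omega$ plays no role.
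\end{rem}

\begin{rem}
Under the positivity assumptions of \cite{PR}, let $\operatorname{Re}\lambda<-\Lambda$. By \eqref{bottom} there is $W$ with $H(\nabla W,x)>\operatorname{Re}\lambda$ on $\overline\Omega$. Then $\mathcal K(x,\nabla W+i\theta)(a-\lambda)^{-1}$ has spectral radius less than one for all $\theta$. Expanding $\log D$ in traces, we see that near $p=\nabla W(x)$ the function $R$ is constant in $p$ and harmonic in $\lambda$. Hence $W$ is optimal in \eqref{Psi}, and $\mu$ is supported in $\{\operatorname{Re}\lambda\ge-\Lambda\}$.
\end{rem}

Below we write $n=\ve^{-d}$ and denote the trace norm by $\|\cdot\|_1$. Constants $C,c$ may depend on $\lambda$ but not on $\ve$.

\section{Periodic case}\label{periodic}

A translation invariant kernel that is constant on products of cells acts on cellwise constant functions as a Toeplitz matrix. In this model the perturbation can be a real potential, and the bulk can be left untouched.

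Let $d\ge2$ and let $\Omega\ni0$ be bounded, open and convex. Put
\[
Z=\Z^d\cap\ve^{-1}\Omega,\qquad T_\ve=(t_{z-z'})_{z,z'\in Z},\qquad t(\zeta)=\sum_{|k|_\infty\le r}t_ke^{\zeta\cdot k},
\]
where $t_k\in\mathbb C$ and $t_k=0$ for $|k|_\infty>r$. We assume that every vector of $\Z^d$ is a sum of vectors from $\Gamma=\{k\ne0:t_k\neq0\}$. The Ronkin function of $t-\lambda$ and its minimum are
\[
R(\lambda,p)=\frac1{(2\pi)^d}\int_{[0,2\pi]^d}\log|t(p+i\theta)-\lambda|\,d\theta,\qquad \psi(\lambda)=\min_{p\in\R^d}R(\lambda,p).
\]
The function $R(\lambda,\cdot)$ is convex and globally Lipschitz, and $R(\lambda,p)\ge\log|t_k|+k\cdot p$ for each vertex $k$ of the convex hull of $\Gamma$; see \cite{PaRu}. In particular it tends to $+\infty$ as $|p|\to\infty$.

\begin{thm}\label{amoeba}
Let $0<\beta<1/(24d)$, and let $\ve^N\le\delta\le1$ for some fixed $N$. Let $V_z=\delta\xi_z$ in the layer
\[
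S=\{z\in Z:\ \ve z\notin(1-\ve^\beta)\Omega\}
\]
and $V_z=0$ elsewhere. Here the $\xi_z$ are independent copies of a bounded real random variable with bounded density. Then the normalized eigenvalue counting measure of $T_\ve+\operatorname{diag}(V_z)$ converges weakly in probability to $\frac1{2\pi}\Delta\psi$.
\end{thm}

\begin{rem}\label{square}
The perturbation cannot be dropped. Let $\Omega=(-1,1)^2$ and $t=e^{\zeta_1}+e^{-\zeta_1}+e^{\zeta_2}+e^{-2\zeta_2}$. Let $R_2$ be the one-dimensional Ronkin function for the symbol $e^{\zeta}+e^{-2\zeta}$. By separation of variables and Hirschman's theorem \cite{Hi}, the limit distribution for $T_\ve$ has potential
\[
\frac1{2\pi}\int_0^{2\pi}\min_pR_2(\lambda-2\cos\theta,p)\,d\theta,
\quad\text{while}\quad
\psi(\lambda)=\min_p\frac1{2\pi}\int_0^{2\pi}R_2(\lambda-2\cos\theta,p)\,d\theta .
\]
By Jensen's formula, the unique minimizer of $R_2(0,\cdot)$ is $0$, and that of $R_2(3\cdot2^{-2/3},\cdot)$ is $\frac13\log2$. So the two potentials differ near $\lambda=0$.
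\end{rem}

\subsection{Problem reduction}

Let $X$ be a $\nu\times\nu$ matrix, and let $\mathcal E$ be a set of $q$ positions $\alpha=(i_\alpha,j_\alpha)$ in it. If $v_\alpha$ is added to the entry at $\alpha$ for each $\alpha\in\mathcal E$, the determinant becomes a polynomial $f(v)$ that is affine in each variable.

For $A,B\subset\mathcal E$ with $|A|=|B|$, let $\Delta(A,B)$ be the modulus of the minor of $X$ obtained by deleting the rows $i_\alpha$, $\alpha\in A$, and the columns $j_\alpha$, $\alpha\in B$. We set it to zero if a row or a column is repeated. The empty minor equals one. The coefficient of $\prod_{\alpha\in A}v_\alpha$ in $f$ has modulus $\Delta(A,A)$, and we put
\[
\|f\|_\delta=\max_{A\subset\mathcal E}\delta^{|A|}\Delta(A,A).
\]
For $\xi$ as in Theorem \ref{amoeba}, a standard complex Gaussian $g$, and $u,v\in\mathbb C$, we have
\begin{equation}\label{one}
\begin{aligned}
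\E\log|u+v\xi|&\ge\log\max(|u|,|v|)-C,\\
\E\log|u+vg|&\ge\log\max(|u|,|v|/3).
\end{aligned}
\end{equation}
The first inequality follows from the bounds on $\xi$ and its density, and the second from Jensen's formula. Applying them to one variable at a time gives
\begin{equation}\label{many}
\E\log|f(\delta\xi)|\ge\log\|f\|_\delta-Cq,\qquad \E\log|f(3\delta g)|\ge\log\|f\|_\delta .
\end{equation}

The next lemma shows that, after a suitable diagonal weighting, $\|f\|_\delta$ controls also the minors with $A\ne B$. We write $\phi(A)=\sum_{\alpha\in A}\phi(\alpha)$.

\begin{lem}\label{gauge}
If $f\not\equiv0$ and $\delta>0$, there is $\phi:\mathcal E\to\R$ such that
\[
\Bigl(\frac\delta{4q^{10}}\Bigr)^{|A|}\Delta(A,B)\,e^{\phi(B)-\phi(A)}\le\|f\|_\delta\qquad\text{whenever }|A|=|B|.
\]
\end{lem}

\begin{proof}
Put $K=2q^5$ and $\delta_1=\delta/K$. Append to $X$, for each $\alpha\in\mathcal E$, the unit row with a one in column $j_\alpha$. Denote the resulting $(\nu+q)\times\nu$ matrix by $X'$. Let $u_\alpha\in\mathbb C^{\nu+q}$ be $\delta_1$ times the unit vector of row $i_\alpha$, and let $w_\alpha$ be the unit vector of the row appended for $\alpha$. Then
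\[
\bigl|\det\bigl(X',(u_\alpha)_{\alpha\in A},(w_\alpha)_{\alpha\notin B}\bigr)\bigr|=\delta_1^{|A|}\Delta(A,B).
\]
Let $A_0$ maximize this quantity among the pairs with $A=B$. Put $(b_\alpha,b'_\alpha)=(u_\alpha,w_\alpha)$ for $\alpha\in A_0$, and $(b_\alpha,b'_\alpha)=(w_\alpha,u_\alpha)$ otherwise. The $b_\alpha$ form a basis modulo the columns of $X'$. In this basis write $b'_\alpha=\sum_{\alpha'}T_{\alpha'\alpha}b_{\alpha'}$. By Cramer's rule,
\begin{equation}\label{ratio}
\delta_1^{|A|}\Delta(A,B)=\delta_1^{|A_0|}\Delta(A_0,A_0)\,|\det T[P,P']|,
\end{equation}
where $T[P,P']$ is the submatrix with rows $P=(A_0\setminus A)\cup(B\setminus A_0)$ and columns $P'=(A\setminus A_0)\cup(A_0\setminus B)$. Note that $1_P-1_{P'}=1_B-1_A$ and $|P'|\le|A|+|A_0|$. By maximality, every principal minor of $T$ has modulus at most one.

We claim that every cycle of $l$ distinct indices satisfies
\begin{equation}\label{cycle}
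|T_{\alpha_1\alpha_2}T_{\alpha_2\alpha_3}\cdots T_{\alpha_l\alpha_1}|\le(2l^4)^l.
\end{equation}
Suppose not, and take a shortest violating cycle. After a diagonal similarity, all its entries have the same modulus $\omega>2l^4$. Consider the principal submatrix on this cycle. Each of its other entries closes, with an arc of the cycle, a cycle of some length $k<l$. In each row every $k\in\{1,\dots,l-1\}$ occurs once. By minimality, such an entry has modulus at most $(2k^4)^k\omega^{1-k}\le\omega(k/l)^{4k}$. Splitting the sum at $k=l/2$, we find
\[
\sum_{k=1}^{l-1}(k/l)^{4k}\le\sum_{k\ge1}16^{-k}+\sum_{k\ge1}e^{-2k}<\frac12 .
\]
So in each row the entry of the cycle exceeds twice the sum of the others. The principal minor therefore has modulus at least $(\omega/2)^l>1$. This contradiction proves \eqref{cycle}.

Give the edge $\alpha'\to\alpha$ the weight $\log(|T_{\alpha'\alpha}|/2q^4)$. By \eqref{cycle} no cycle has positive weight. Let $\phi(\alpha)$ be the largest weight of a path ending at $\alpha$, the empty path included. Then $|T_{\alpha'\alpha}|e^{\phi(\alpha')-\phi(\alpha)}\le2q^4$, and hence
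\[
|\det T[P,P']|\,e^{\phi(B)-\phi(A)}\le K^{|P'|}\le K^{|A|+|A_0|}.
\]
Substituting this in \eqref{ratio} proves the lemma.
\end{proof}

\subsection{Convergence of regularized determinants}

For a square matrix $X$ and $0<\gamma\le1$ put $\Phi_\gamma(X)=\frac12\log\det(\gamma^2+XX^*)$. We use two stability estimates:
\begin{gather}
|\Phi_\gamma(X)-\Phi_\gamma(X')|\le\gamma^{-1}\|X-X'\|_1,\label{lip}\\
\log|\det(X\oplus I+E)|\le\Phi_\gamma(X)+\gamma^{-1}\|E\|_1.\label{upper}
\end{gather}
In the second one, $I$ may act in a space of any dimension. Estimate \eqref{lip} follows by differentiation, since $\|X^*(\gamma^2+XX^*)^{-1}\|\le\gamma^{-1}$. For \eqref{upper}, multiply by $(\gamma^2+XX^*)^{-1/2}\oplus I$. The product is a contraction plus an operator $E'$ with $\|E'\|_1\le\gamma^{-1}\|E\|_1$. Its determinant is at most $\prod_j(1+s_j(E'))$ in modulus, where the $s_j$ are the singular values.

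If $X$ consists of blocks $X_{zz'}$ indexed by lattice sites, let $X_\phi$ have the blocks $e^{\phi(z)-\phi(z')}X_{zz'}$. Write $X\langle A,B\rangle$ for the minor with the rows $A$ and the columns $B$ deleted. A function of the sites is also regarded as a function of the row and column indices. The Cauchy--Binet formula gives
\begin{equation}\label{CB}
e^{2\Phi_\gamma(X_\phi)}=\sum_{|A|=|B|}\gamma^{2|A|}|X\langle A,B\rangle|^2e^{2\phi(B)-2\phi(A)}.
\end{equation}
Thus $\Phi_\gamma(X_\phi)$ is jointly convex in $(\phi,\log\gamma)$.

For slowly varying $\phi$ we need a Szeg\H o type formula with a remainder. Let $M_k(x)$, $|k|_\infty\le r$, be $m\times m$ matrices that are bounded and Lipschitz in $x$ in operator norm, uniformly in $m$. Put
\[
R_\gamma(x,p)=\frac1{(2\pi)^d}\int_{[0,2\pi]^d}\Phi_\gamma\Bigl(\sum_kM_k(x)e^{(p+i\theta)\cdot k}\Bigr)d\theta .
\]

\begin{lem}\label{szego}
Let $Q\subset\Z^d$ have at most $Cn$ sites. Suppose that, for every $L\ge1$, at most $Cn\ve L$ of them lie within distance $L$ of the complement. Let $X=(X_{zz'})_{z,z'\in Q}$ satisfy $\|X_{zz'}-M_{z-z'}(\ve z)\|\le C\ve$ for $|z-z'|_\infty\le r$, and let its other blocks vanish. If $\phi\in C^2(\R^d)$, $e^{rd|\nabla\phi|}\le b$ and $|\nabla^2\phi|\le\ve^{1/3}$, then
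\[
\Bigl|\Phi_\gamma(X_\phi)-\sum_{z\in Q}R_\gamma(\ve z,\nabla\phi(z))\Bigr|\le Cn\,mb\,\gamma^{-1}\ve^{1/6},
\]
with $C$ independent of $m$, $b$ and $\gamma$.
\end{lem}

\begin{proof}
Tile $\Z^d$ by cubes of side $L=\lceil\ve^{-1/6}\rceil$ and delete the blocks that join different cubes. On the cubes not contained in $Q$ replace $X_\phi$ by the identity. In each remaining cube freeze $\ve z$ and $\nabla\phi$ at one site, and add the blocks that close the cube into a discrete torus. These changes have total trace norm at most
\[
Cn\,mb\,(L^{-1}+\ve L+\ve^{1/3}L)\le Cn\,mb\,\ve^{1/6}.
\]
Now use \eqref{lip}. On each torus the Fourier transform turns $\Phi_\gamma$ into $L^d$ times a Riemann sum for $R_\gamma$, with mesh $2\pi/L$. By \eqref{lip}, the integrand is bounded by $Cmb/\gamma$ and is Lipschitz in $(x,p,\theta)$ with the same constant. This gives the estimate.
\end{proof}

We smooth a function $\phi$ on $\Z^d$ as follows. Extend it by the constant $\phi(z)$ to $z+Y$, and convolve with a smooth mollifier of radius $h\ge1$. Call the result $\phi^h$. On $\Z^d$ it is a convex combination of translates $\phi(\cdot+y)$ with $y\in\Z^d$, $|y|\le h+d$. Moreover,
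\begin{equation}\label{moll}
|\nabla\phi^h(\xi)|+h|\nabla^2\phi^h(\xi)|\le Ch^{-d}\sum|\phi(z)-\phi(z')|,
\end{equation}
where the sum is over nearest neighbours within distance $h+2d$ of $\xi$.

The passage from determinants to eigenvalues is the usual one.

\begin{lem}\label{sub}
Let $u_\ve$, $\ve\to0$, be a sequence of random subharmonic functions in a connected open set $\mathcal O\subset\mathbb C$, and let $\Psi:\mathcal O\to[-\infty,\infty)$. Assume that:
\begin{itemize}
\item[(i)] $\E\sup_Ku_\ve^+\le C_K$ for compact $K\subset\mathcal O$, and $\E u_\ve(\lambda_0)\ge-C$ for some $\lambda_0$;
\item[(ii)] for a.e.\ $\lambda$, $\E(u_\ve(\lambda)-c)^+\to0$ whenever $c>\Psi(\lambda)$;
\item[(iii)] for a.e.\ $\lambda$, $\liminf\E u_\ve(\lambda)\ge\Psi(\lambda)$.
\end{itemize}
Then $\Psi\in L^1_{\rm loc}$, and the measures $\Delta u_\ve$ converge vaguely in probability to $\Delta\Psi\ge0$.
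\end{lem}

\begin{proof}
By (i) the subharmonic functions $\E u_\ve$ are relatively compact in $L^1_{\rm loc}$ \cite[Theorem 4.1.9]{Ho}. By (ii) and (iii) they converge to $\Psi$ a.e., hence in $L^1_{\rm loc}$. Next,
\[
\E|u_\ve-\Psi|=2\E(u_\ve-\Psi)^+-(\E u_\ve-\Psi).
\]
The first term tends to zero a.e.\ and is locally dominated by $C+2|\Psi|$. So $\E\int_K|u_\ve-\Psi|\to0$. It remains to apply the Laplacian and use that $\Delta u_\ve\ge0$.
\end{proof}

\subsection{Proof of Theorem \ref{amoeba}}

Put $M=T_\ve-\lambda$, $V=\operatorname{diag}(V_z)$ and $u_\ve=|Z|^{-1}\log|\det(M+V)|$. We omit $\lambda$ from $R$ and $R_\gamma$. The matrices $T_\ve+V$ are uniformly bounded, so their spectra lie in a fixed disc and condition (i) of Lemma \ref{sub} holds with $\mathcal O=\mathbb C$.

Conjugate by $e^{p\cdot z}$ and note that $\|V\|_1=o(n)$. Then \eqref{upper} and Lemma \ref{szego} give $u_\ve\le R_\gamma(p)+o(1)$ for fixed $p$ and $\gamma$. Since $R_\gamma\downarrow R$ as $\gamma\downarrow0$, condition (ii) holds with $\Psi=\psi$.

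It remains to prove (iii). It is enough to work along a summable sequence of values of $\ve$. Let $Z_0=Z\setminus S$. For a.e.\ $\lambda$ the following two bounds hold:
\begin{gather}
|\det M[Z_0,Z_0]|\ge\ve^{Cn}\quad\text{for all small }\ve,\label{crude}\\
\int_{|p|\le P}(R_\gamma(p)-R(p))\,dp\le C_P\,\gamma\quad\text{for all }P,\gamma.\label{rate}
\end{gather}
Indeed, the discs of radius $\ve^d$ around the eigenvalues of $T_\ve[Z_0,Z_0]$ have total area $O(\ve^d)$, so \eqref{crude} follows from the Borel--Cantelli lemma. For \eqref{rate}, use $\frac12\log(1+\gamma^2/|w|^2)\le\gamma/|w|$, the local integrability of $1/|w|$ in $\mathbb C$, and Fubini's theorem. Fix such a $\lambda$.

\medskip\noindent\emph{Step 1: the weight.}
Apply \eqref{many} and Lemma \ref{gauge} to the diagonal positions in $S$. By \eqref{crude}, $f\not\equiv0$. We obtain $\phi$ on $S$, which we extend by zero, such that
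\begin{equation}\label{Xi}
\log|\det M_\phi[A,B]|\le\Xi:=|Z|\,\E u_\ve+C|S||\log\ve|
\end{equation}
whenever $Z_0\subset A,B\subset Z$ and $|A|=|B|$. Here $|S||\log\ve|=o(n)$ and $\Xi\le Cn$.

\medskip\noindent\emph{Step 2: smoothing the weight.}
Define the depth of $\xi\in\R^d$ as $\ve^{-\beta}(1-|\ve\xi|_\Omega)$, where $|\cdot|_\Omega$ is the Minkowski functional of $\Omega$. Thus $S$ consists of the sites of depth in $(0,1]$.

Let $k\in\Gamma$, and let $P$ be a set of sites of depth in $[0.1,0.9]$ that are congruent modulo $2r+1$. The submatrix with rows $Z_0\cup P$ and columns $Z_0\cup(P-k)$ is block diagonal. Hence \eqref{crude} and \eqref{Xi} give
\[
\sum_{z\in P}\bigl(\log|t_k|+\phi(z)-\phi(z-k)\bigr)\le Cn|\log\ve| .
\]
Choose $P$ to collect the positive terms, and sum over the residue classes. Each of the vectors $\pm e_i$ is a sum of elements of $\Gamma$. Therefore the sum of $|\phi(z)-\phi(z')|$ over nearest neighbours of depth in $[0.15,0.85]$ is at most $Cn|\log\ve|$.

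Take $h=c\,\ve^{\beta-1}$, with $c$ so small that a shift of length $h+2d$ changes the depth by less than $0.02$. By \eqref{moll},
\[
|\nabla\phi^h|\le C\ell,\qquad \ell:=\ve^{-d\beta}|\log\ve|,
\]
in the shell of depths $[0.2,0.8]$. This shell is a bi-Lipschitz image of a spherical shell, uniformly in $\ve$, and $d\ge2$. So $\phi^h$ is $C\ell$-Lipschitz on it for the Euclidean distance. Extend it from the shell to a $C\ell$-Lipschitz function on $\R^d$ and smooth it once more. The result $\tilde\phi$ satisfies
\[
|\nabla\tilde\phi|+h|\nabla^2\tilde\phi|\le C\ell\quad\text{in }\R^d.
\]
On the sites of depth in $[0.4,0.6]$ it is a convex combination of translates $\phi(\cdot+y)$ with $|y|\le2(h+d)$.

Let $Q$ be the set of sites of depth greater than $1/2$. Let $\partial Q$ consist of the sites within $\ell^\infty$-distance $r$ of both $Q$ and its complement. For a weight $\varphi$ put
\[
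\mathcal H(\varphi)=\max\bigl\{\log|\det M_\varphi[Q,B]|:\ |B|=|Q|,\ B\triangle Q\subset\partial Q\bigr\}.
\]
This is a convex function that depends only on $\varphi|_{\partial Q}$. By translation invariance and \eqref{Xi}, $\mathcal H(\phi(\cdot+y))\le\Xi$ for all the shifts $y$ above. Hence
\begin{equation}\label{HXi}
\mathcal H(\tilde\phi)\le\Xi .
\end{equation}

\medskip\noindent\emph{Step 3: two bounds for $\mathcal H$.}
From now on $\gamma=\ve^{1/12}$. Let $\varphi$ have bounded gradient and $|\nabla^2\varphi|\le\ve^{1/3}$. Up to the order of the columns, $M_\varphi[Q,B]$ differs from $M_\varphi[Q,Q]$ in $O(n\ve)$ bounded columns. So \eqref{upper} and Lemma \ref{szego} give
\begin{equation}\label{Hup}
\mathcal H(\varphi)\le\sum_{z\in Q}R_\gamma(\nabla\varphi(z))+Cn\gamma .
\end{equation}
For linear weights with bounded slope $p$ we claim that
\begin{equation}\label{Hlow}
\mathcal H(p\cdot z)\ge|Q|R(p)-Cn\bigl(R_\gamma(p)-R(p)+\gamma\bigr).
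\end{equation}
Embed $Z$ in a discrete torus of side $L_0=\lceil C/\ve\rceil$, and consider on it the convolution matrix with symbol $t(p+i\theta_0+i\theta)-\lambda$. The average over $\theta_0$ of the logarithm of the modulus of its determinant is $L_0^dR(p)$. Choose $\theta_0$ for which this logarithm is at least the average. The phases $e^{i\theta_0\cdot k}$ do not affect the moduli of the minors with rows $Q$.

Expand the determinant along the rows $Q$ by Laplace's formula. Only column sets $B$ with $B\triangle Q\subset\partial Q$ contribute, and there are at most $e^{Cn\ve}$ of them. The argument for \eqref{Hup}, applied after cutting the torus open, bounds each complementary minor by $\exp\bigl((L_0^d-|Q|)R_\gamma(p)+Cn\gamma\bigr)$. This proves \eqref{Hlow}.

\medskip\noindent\emph{Step 4: conclusion by convexity.}
Put $\sigma=\ve^{1/24}/\ell$ and $\varphi_p=(1+\sigma)p\cdot z-\sigma\tilde\phi$. For bounded $p$, estimate \eqref{Hup} applies to $\varphi_p$. By convexity,
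\begin{equation}\label{reflect}
\sigma\mathcal H(\tilde\phi)\ge(1+\sigma)\mathcal H(p\cdot z)-\mathcal H(\varphi_p).
\end{equation}
Fix $\eta>0$ and a smooth even probability density $\varrho$ supported in $\{|p|\le\eta\}$. Let $p_0$ minimize the smooth function $\tilde R=R*\varrho$. We average \eqref{reflect} over $p$ with density $\varrho(p-p_0)$. By \eqref{rate}, this allows us to replace $R_\gamma$ by $R$ in \eqref{Hup} and \eqref{Hlow}, at the cost $O(n\gamma)$.

Let $C_0$ be the Lipschitz constant of $R$. Since $\nabla\tilde R(p_0)=0$, for $|v|\le C\ell$ the average of $R((1+\sigma)p-\sigma v)$ is at most
\[
\tilde R\bigl(p_0+\sigma(p_0-v)\bigr)+C_0\sigma\eta\le\tilde R(p_0)+C\sigma^2\ell^2+C_0\sigma\eta .
\]
Therefore
\[
\mathcal H(\tilde\phi)\ge|Q|\bigl(\tilde R(p_0)-C_0\eta\bigr)-Cn(\sigma\ell^2+\gamma/\sigma).
\]
Here $\tilde R(p_0)\ge\psi(\lambda)$, and $\sigma\ell^2=\gamma/\sigma=\ve^{1/24}\ell\to0$ because $d\beta<1/24$. Since $|Q|/|Z|\to1$, \eqref{HXi} yields $\liminf\E u_\ve\ge\psi(\lambda)-C_0\eta$. Letting $\eta\to0$ gives (iii). Theorem \ref{amoeba} is proved.\qed

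\section{Locally periodic case}\label{locper}

We now prove Theorem \ref{main}. Fix $0<\tau<\min(N,1/24)$ and put $\delta=\ve^N$, $m=\lceil\ve^{-\tau}\rceil$. We work in $L^2$ of the union of the cells that meet $\Omega$, and we write operators as block matrices in the basis $\chi_{zj}$. We call $j$ the mode of $\chi_{zj}$.

Let $K$ be the integral operator with the kernel $\ve^{-d}J\kappa$ from \eqref{op}. Let $\Pi_m$ be the projection on the modes $j\le m$, and put
\[
U=1_\Omega(a-\lambda)^{-1},\qquad K_m=\Pi_mK\Pi_m,\qquad U_m=\Pi_mU\Pi_m .
\]
The blocks of $K$ have uniformly smooth kernels, so their entries decay faster than any power of $jl$. Consequently
\[
\delta^{-2}\sum(jl)^{2s}\bigl|(K-K_m)_{zj,z'l}\bigr|^2\to0 .
\]
By the Cameron--Martin formula, the total variation distance between the laws of $K+\delta G$ and $K_m+\delta G$ tends to zero. We may therefore replace $K$ by $K_m$ in $\mathcal L_\ve^\omega$. After this replacement the eigenvalues in $\mathcal O$ are the zeros, with multiplicity, of a perturbation determinant \cite[Chapter IV]{GK}. So it suffices to verify the hypotheses of Lemma \ref{sub} for
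\[
u_\ve(\lambda)=\ve^d\log\bigl|\det\bigl(I-(K_m+\delta G)U\bigr)\bigr| .
\]

We will repeatedly use the following fact: removing an independent, centred, circularly symmetric Gaussian part of the matrix does not increase $\E\log|\det|$. This is the sub-mean value inequality in the phase of that part.

We have $\|K_m\|_1+\E\|G\|_1\le Cn$, which gives the first half of (i). For large $|\lambda_0|$ we have $\|K_mU\|\le1/2$. Removing all the noise then gives $\E u_\ve(\lambda_0)\ge-C$. So (i) holds, and we fix $\lambda\in\mathcal O$.

Let $Z^\circ$ index the cells contained in $\Omega$. Let $Z\subset Z^\circ$ consist of the sites at distance greater than a large constant from the complement of $\ve^{-1}\Omega$. Since $\Omega$ is a Lipschitz domain, any $z,z'\in Z$ are joined in $Z^\circ$ by a lattice path of length at most $C|z-z'|$. Moreover, $Z$ satisfies the hypothesis of Lemma \ref{szego}. Let $M$ be the restriction of $I-K_mU_m$ to $Z\times\{1,\dots,m\}$, and put
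\[
F(\phi,\gamma)=\Phi_\gamma(M_\phi),\qquad \phi_W(z)=\ve^{-1}W(\ve z).
\]
We first homogenize the deterministic convex functional $F$.

\begin{lem}\label{hom}
(a) For $W\in C_0^\infty(\R^d)$,
\[
\limsup_{\ve\to0}\ve^dF(\phi_W,\ve^\tau)\le\int_\Omega R(\lambda,x,\nabla W)\,dx .
\]
(b) Let $C_1$ be fixed, and let $\phi=\phi_\ve:\Z^d\to\R$ have Lipschitz constant at most $C_1|\log\ve|$. Then
\[
\liminf_{\ve\to0}\ve^dF(\phi,\ve^{C_1})\ge\Psi(\lambda).
\]
\end{lem}

\begin{proof}
Let $\mathcal B_k(x)$ be the operator in $L^2(Y)$ with kernel
\[
\frac{J(k+\xi-\eta)\kappa(x,x,\xi,\eta)}{a(x,\eta)-\lambda},
\]
and put $\mathcal B(x,\zeta)=\sum_k\mathcal B_k(x)e^{\zeta\cdot k}$. Multiplication by $e^{\zeta\cdot\xi}$ conjugates $\mathcal B(x,\zeta)$ to $\mathcal K(x,\zeta)(a-\lambda)^{-1}$. Hence $\det(I-\mathcal B)=D$. By smoothness, $\|\mathcal B_k-\Pi_m\mathcal B_k\Pi_m\|_1$ decays faster than any power of $\ve$, and Lemma \ref{szego} applies to $M$ with
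\[
M_k(x)=\Pi_m(\delta_{k0}I-\mathcal B_k(x))\Pi_m .
\]
Suppose that $b\le\ve^{-\tau}$ and $\gamma\ge\ve^{2\tau}$. Then $mb\gamma^{-1}\ve^{1/6}\to0$. Using the bounds on $R_\gamma$ from the proof of that lemma to replace the sum by an integral, we get
\begin{equation}\label{sz}
\ve^dF(\phi,\gamma)=\int_\Omega R_\gamma\bigl(x,\nabla\phi(x/\ve)\bigr)\,dx+o(1),
\end{equation}
uniformly over the weights allowed in the lemma.

(a) Let $\gamma=\ve^\tau$, so that $m\gamma^2\to0$. Write $\mathcal B'=\Pi_m\mathcal B\Pi_m$. The integrand in $R_\gamma$ is
\[
\tfrac12\log\det\bigl(\gamma^2\Pi_m+(I-\mathcal B')(I-\mathcal B')^*\bigr).
\]
For bounded $p$, the operator under the determinant converges in trace norm to $(I-\mathcal B)(I-\mathcal B)^*$, uniformly in $x$, $p$ and $\theta$. Now (a) follows from \eqref{sz} and Fatou's lemma.

(b) We first prove the bound for a less steep weight and a larger $\gamma$. Assume that $\gamma\ge\ve^{2\tau}$ and that $\phi$ has Lipschitz constant at most $c|\log\ve|$, with $c$ small. Put $h=\ve^{-1/2}$. By \eqref{moll}, $\phi^h$ satisfies the hypotheses of Lemma \ref{szego} with $b=\ve^{-\tau}$.

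Translating the weight by $y\in\Z^d$ is equivalent to translating the coefficients and the set $Z$. This changes the blocks by $O(b\ve|y|)$ and the set by $O(n\ve|y|)$ sites. So by \eqref{lip}, for $|y|\le h+d$,
\[
|F(\phi(\cdot+y),\gamma)-F(\phi,\gamma)|\le Cn\,mb\,\gamma^{-1}\ve h=o(n).
\]
By convexity, $F(\phi,\gamma)\ge F(\phi^h,\gamma)-o(n)$.

Next, apply \eqref{upper} to the symbol, with $E=\mathcal B'-\mathcal B$. It gives $R_\gamma(x,p)\ge R(\lambda,x,p)-o(1)$, uniformly for $e^{rd|p|}\le\ve^{-\tau}$. The function $\ve\phi^h(x/\ve)$, cut off outside $\overline\Omega$, is admissible in \eqref{Psi}. Thus \eqref{sz} yields
\begin{equation}\label{mild}
\ve^dF(\phi,\gamma)\ge\Psi(\lambda)-o(1).
\end{equation}

Now let $\phi$ be as in (b). We may assume that $\Psi(\lambda)>-\infty$. Fix $\sigma\in(0,1)$ with $\sigma C_1\le\min(\tau,c/2)$. Given $\eta>0$, choose $W$ with $\int_\Omega R(\lambda,x,\nabla W)\,dx\le\Psi(\lambda)+\eta$. For small $\ve$, estimate \eqref{mild} applies to the weight $(1-\sigma)\phi_W+\sigma\phi$ with $\gamma=\ve^{(1-\sigma)\tau+\sigma C_1}$. Joint convexity and (a) give
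\[
\Psi(\lambda)-o(1)\le(1-\sigma)(\Psi(\lambda)+\eta)+\sigma\ve^dF(\phi,\ve^{C_1}).
\]
Since $\sigma$ does not depend on $\eta$, this proves (b).
\end{proof}

We can now verify (ii). Write $I-(K_m+\delta G)U=M\oplus I+E$. The operator $E$ has three parts:
\begin{itemize}
\item the noise $-\delta GU$;
\item $O(n\ve)$ blocks of bounded trace norm near the boundary;
\item the blocks of $-K_mU(I-\Pi_m)$ on $Z$, which are smaller in trace norm than any power of $\ve$, by smoothness.
\end{itemize}
Hence $\E\|E_{\phi_W}\|_1\le Cn(\delta+\ve)$ for fixed $W$. Conjugation does not change the determinant, so \eqref{upper} gives
\[
\E\bigl(u_\ve-\ve^dF(\phi_W,\ve^\tau)\bigr)^+\le C\ve^{-\tau}(\delta+\ve)\to0 .
\]
Together with Lemma \ref{hom}(a), this proves (ii). Condition (iii) follows from Lemma \ref{hom}(b) and the next lemma.

\begin{lem}\label{lower}
There is $C_1$ such that, for all small $\ve$, some $\phi:\Z^d\to\R$ with Lipschitz constant at most $C_1|\log\ve|$ satisfies
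\[
\E u_\ve\ge\ve^dF(\phi,\ve^{C_1})-o(1).
\]
\end{lem}

\begin{proof}
\emph{Step 1: reduction to a finite matrix.}
Put $m'=\lceil\ve^{-d-1}\rceil$, and remove the noise in all modes above $m'$. The determinant becomes
\[
\det\bigl(I-(K_m+\delta G')U_{m'}\bigr),\qquad G'=\Pi_{m'}G\Pi_{m'}.
\]
The remaining noise entries have standard deviation at least $\delta_1=\delta\,m'^{-2s}$.

Consider the rows of $K_m+\delta G'$ at sites outside $Z^\circ$. Those of mode $j>m$ are centred, and we remove them. Each of the other $O(mn\ve)$ rows is a Gaussian vector $v$ with bounded mean. Its covariance is at least $\delta_1^2I$ on the positions that carry noise, and its mean vanishes elsewhere. The determinant is an affine function $L(v)$ of this row, so \eqref{one} gives
\[
\E\log|L(v)|\ge\log|L(0)|-C|\log\ve| .
\]
We can thus set all these rows to zero at a total cost $o(n)$. The determinant then reduces to the principal minor on $Z^\circ\times\{1,\dots,m'\}$.

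The set $\{(t-\lambda)^{-1}:a_-\le t\le a_+\}$ lies in a half-plane at positive distance from the origin. Hence, on the cells of $Z^\circ$, the blocks of $U_{m'}$ have bounded inverses. The rows of $\delta G'U_{m'}$ are therefore independent circular Gaussian vectors with covariance at least $(3\delta_2)^2I$, where $\delta_2=c\,\delta_1$, on the set
\[
\mathcal E=\{(zj,z'l):\ z,z'\in Z^\circ,\ |z-z'|_\infty\le r,\ j,l\le m'\}.
\]
We remove the excess covariance. Let $X$ be $I-K_mU_{m'}$ on $Z^\circ\times\{1,\dots,m'\}$, and let $f$ be the polynomial associated with $X$ and $\mathcal E$. Since $\mathcal E$ contains the diagonal, $f\not\equiv0$. By \eqref{many},
\begin{equation}\label{Xi2}
\Xi:=\log\|f\|_{\delta_2}\le n\,\E u_\ve+o(n)\le Cn .
\end{equation}

\emph{Step 2: a Lipschitz weight.}
Lemma \ref{gauge} provides a function $\phi_0$ on $\mathcal E$. For $z\in Z^\circ$ put
\[
\phi^-(z)=\max_{j\le m'}\ \min_{\alpha\text{ in row }zj}\phi_0(\alpha),\qquad
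\phi^+(z)=\min_{l\le m'}\ \max_{\alpha\text{ in column }zl}\phi_0(\alpha).
\]
If $|z-z'|_\infty\le r$, every row of $z$ meets every column of $z'$ in a position of $\mathcal E$. Hence
\begin{equation}\label{order}
\phi^-(z)\le\phi^+(z')\qquad\text{for }|z-z'|_\infty\le r .
\end{equation}
Let $A$ be a set of rows and $B$ a set of columns, with $|A|=|B|$. Represent each row by its minimizing position and each column by its maximizing position. Lemma \ref{gauge} then gives
\begin{equation}\label{minors}
\delta_3^{|A|}\,|X\langle A,B\rangle|\,e^{\phi^+(B)-\phi^-(A)}\le e^\Xi,\qquad \delta_3:=\frac{\delta_2}{4|\mathcal E|^{10}}\ge\ve^C .
\end{equation}

The rows of $X$ of mode $j>m$ are rows of the identity. Fix $z$, and let $A=B$ consist of the modes $j\le m$ at all sites together with all the modes at $z$. Then $X\langle A,B\rangle=1$. Since $\phi^+\ge\phi^-$ everywhere, \eqref{Xi2} and \eqref{minors} imply
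\[
m'\bigl(\phi^+(z)-\phi^-(z)\bigr)\le Cn+C(mn+m')|\log\ve| .
\]
As $m'\ge mn$ for small $\ve$, we get $\phi^+-\phi^-\le C|\log\ve|$. By \eqref{order}, the values of $\phi^+$ at neighbouring sites differ by at most $C|\log\ve|$. Thus $\phi^+$ is $C|\log\ve|$-Lipschitz on $Z$. Let $\phi$ be an extension of $\phi^+|_Z$ to $\Z^d$ with the same Lipschitz constant.

\emph{Step 3: summing the minors.}
Let $A,B\subset Z\times\{1,\dots,m\}$ with $|A|=|B|$. Add to both sets the modes $j\le m$ at the sites of $Z^\circ\setminus Z$. The corresponding minor of $X$ equals $M\langle A,B\rangle$ up to sign. There are $O(mn\ve)$ added modes and $\phi^-\le\phi^+$, so \eqref{minors} gives
\[
\delta_3^{|A|}\,|M\langle A,B\rangle|\,e^{\phi(B)-\phi(A)}\le e^{\Xi+o(n)} .
\]
There are at most $(m|Z|)^{2k}$ pairs with $|A|=|B|=k$. By \eqref{CB}, $F(\phi,\gamma)\le\Xi+o(n)$ for every $\gamma\le\delta_3/(2m|Z|)$. This includes $\gamma=\ve^{C_1}$ when $C_1$ is large. The lemma now follows from \eqref{Xi2}.
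\end{proof}

All the hypotheses of Lemma \ref{sub} hold along every sequence $\ve\to0$. Theorem \ref{main} is proved.\qed

\begin{thebibliography}{99}\small
\bibitem{BPZ} A. Basak, E. Paquette, O. Zeitouni, Spectrum of random perturbations of Toeplitz matrices with finite symbols, \emph{Trans. Amer. Math. Soc.} 373 (2020).
\bibitem{BLPST} A. Brown, A. Laddha, M. Pittu, M. Singh, P. Tetali, Determinant maximization via matroid intersection algorithms, \emph{Proc. 63rd IEEE FOCS} (2022).
\bibitem{CKP} H. Cohn, R. Kenyon, J. Propp, A variational principle for domino tilings, \emph{J. Amer. Math. Soc.} 14 (2001).
\bibitem{GK} I. Gohberg, M. Krein, \emph{Introduction to the Theory of Linear Nonselfadjoint Operators}, AMS, 1969.
\bibitem{HS} M. Hager, J. Sj\"ostrand, Eigenvalue asymptotics for randomly perturbed non-selfadjoint operators, \emph{Math. Ann.} 342 (2008).
\bibitem{Hi} I. I. Hirschman, Jr., The spectra of certain Toeplitz matrices, \emph{Illinois J. Math.} 11 (1967).
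\bibitem{Ho} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators I}, Springer, 1983.
\bibitem{KOS} R. Kenyon, A. Okounkov, S. Sheffield, Dimers and amoebae, \emph{Ann. of Math.} 163 (2006).
\bibitem{Mu} K. Murota, Valuated matroid intersection I: optimality criteria, \emph{SIAM J. Discrete Math.} 9 (1996).
\bibitem{PaRu} M. Passare, H. Rullg{\aa}rd, Amoebas, Monge--Amp\`ere measures, and triangulations of the Newton polytope, \emph{Duke Math. J.} 121 (2004).
\bibitem{PR} A. Piatnitski, V. Rybalko, Homogenization of nonlocal spectral problems, arXiv:2401.16576.
\bibitem{PZ} A. Piatnitski, E. Zhizhina, Homogenization of biased convolution type operators, \emph{Asymptot. Anal.} 115 (2019).
\bibitem{RR} V. Rybalko, A. Rybalko, Short scale asymptotics in nonlocal spectral problems, arXiv:2610.13513.
\bibitem{SS} P. Schmidt, F. Spitzer, The Toeplitz matrices of an arbitrary Laurent polynomial, \emph{Math. Scand.} 8 (1960).
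\bibitem{Sj} J. Sj\"ostrand, Eigenvalue distribution for non-self-adjoint operators with small multiplicative random perturbations, \emph{Ann. Fac. Sci. Toulouse Math.} 18 (2009).
\bibitem{SV} J. Sj\"ostrand, M. Vogel, General Toeplitz matrices subject to Gaussian perturbations, \emph{Ann. Henri Poincar\'e} 22 (2021).
\bibitem{WSW} H.-Y. Wang, F. Song, Z. Wang, Amoeba formulation of non-Bloch band theory in arbitrary dimensions, \emph{Phys. Rev. X} 14 (2024), 021011.
\bibitem{ZYF} K. Zhang, Z. Yang, C. Fang, Universal non-Hermitian skin effect in two and higher dimensions, \emph{Nat. Commun.} 13 (2022), 2496.
\end{thebibliography}

\end{document}
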